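\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\head}[1]{\par\vspace{4mm}\noindent\textbf{#1}}
\newcommand{\pf}{\par\noindent\textbf{Proof: }}
\newcommand{\qed}{\hfill$\square$\par\vspace{2mm}}

\begin{document}

\title{Simple modules in characteristic $p$ of affine Hecke algebras of type $A_{n-1}$ that come from representations of $GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
Let $F$ be a finite extension of $\Qp$, $I$ an Iwahori subgroup of $GL_n(F)$ and $I(1)$ its pro-$p$ radical. Ollivier classified the simple modules of the mod $p$ Iwahori--Hecke algebra of $GL_3(F)$ in [Oll1], in the hope that $I(1)$-invariants would match irreducible representations with simple Hecke modules. This holds for $GL_2(\Qp)$ ([Br], [Vig1]), but one does not get a bijection in general ([BP]; see also [Koz]). A more basic question remains: \emph{which simple modules occur in the invariants of an irreducible representation?}

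Both classifications have been reduced to supersingular objects ([AHHV1], [Abe]), and the simple supersingular modules are known ([Oll2], [Vig2]). Whether they occur in any smooth representation is Question 13 of [AHHV2]. They do for $n=2$ ([Pas]). For $n\geq 3$, supersingular representations are constructed in [HKV], but their Hecke modules are not identified.

We answer the question for the Iwahori--Hecke algebra of $GL_n(F)$, for all $n$ and all $F$ (Theorem 2). If $F\neq\Qp$, every simple module occurs in an irreducible admissible representation. If $F=\Qp$, the same is true apart from an explicit list of modules, which occur in no smooth representation; for $n=3$ the list consists of the modules $P_3(z)$ of [Oll1]. For the pro-$p$ Iwahori--Hecke algebra we settle the two extreme families of supersingular modules of $GL_n(\Qp)$, and this gives the complete answer for $GL_3(\Qp)$ (Theorem 3).

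As in [HKV], admissibility comes from functions on the quotient by a cocompact lattice. We reduce modulo $p$ a theta series on a definite unitary group and obtain one harmonic function on the vertices of the building, provided that $F\neq\Qp$. All our modules are then extracted from such functions by restriction, either from a ramified extension of $F$ or from a larger general linear group.
\par}

\vspace{6mm}

Let $O$ be the ring of integers of $F$, $\varpi$ a uniformizer and $\mathbf F_q\subset R=\overline{\mathbf F}_p$ the residue field. Representations are smooth, with coefficients in $R$. Let $n\geq2$ and $G=GL_n(F)$.

Extend the standard basis of $F^n$ to a sequence $(e_j)_{j\in\Z}$ by $e_{j+n}=\varpi^{-1}e_j$, and let $L_j$ be the lattice spanned by the $e_m$ with $m\leq j$. The group $I$ is the stabilizer of all the $L_j$, and $I(1)$ is the subgroup acting trivially on all the $L_j/L_{j-1}$. Define $\rho\in G$ by $\rho e_j=e_{j+1}$. For $i\in\Z/n$, let $\varphi_i:SL_2(O)\to G$ be the action on $(e_i,e_{i+1})$ that fixes $e_j$ for $j\not\equiv i,i+1$.

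\begin{definition}
Let $\HH$ be the convolution $R$-algebra of $I(1)$-bi-invariant compactly supported functions on $G$. It acts on $\pi^{I(1)}$ by $T_gv=\sum_{x\in I(1)gI(1)/I(1)}xv$. A simple $\HH$-module \emph{occurs} in a representation $\pi$ if it embeds in $\pi^{I(1)}$.
\end{definition}

The Iwahori--Hecke algebra $H$ is the direct factor of $\HH$ on which $I/I(1)$ acts trivially. An $H$-module that occurs in $\pi$ therefore lies in $\pi^I$. We use left modules, and $T_g\mapsto T_{g^{-1}}$ converts them into the right modules of the references. By adjunction, $M$ occurs in some representation if and only if its tensor product over $\HH$ with $\mathrm{ind}_{I(1)}^G1$ is nonzero.

\head{Review of the simple modules:} ([Oll2], [Vig2], [Abe], [AHV], [OV])

\vspace{2mm}

Let $\HH_{\rm aff}\subset\HH$ be the subalgebra supported on $G^0=SL_n(F)I$. It is generated by $I/I(1)$ and the elements $T_i=T_{n_i}$, where $n_i=\varphi_i\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. A character $\chi$ of $\HH_{\rm aff}$ is given by a character $\theta$ of $I/I(1)$ and by values $\chi(T_i)\in\{0,-1\}$. The value $-1$ is allowed only if $\theta\circ\varphi_i$ is trivial on the diagonal torus.

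The \emph{weight} of $\chi$ is the cyclic sequence $\lambda=(\lambda_i)_{i\in\Z/n}$ of integers in $[0,q-1]$ defined by
$$\theta\big(\varphi_i(\mathrm{diag}(a,a^{-1}))\big)=a^{\lambda_i},\qquad \lambda_i=q-1\iff\chi(T_i)=-1 .$$
We have $\sum\lambda_i=\ell(q-1)$ for an integer $0\leq\ell\leq n$, which we call the \emph{level}. We write $\omega_i$ for the sequence with $1$ in place $i$ and $0$ elsewhere.

Let $r$ be the least positive integer such that conjugation by $\rho^r$ fixes $\chi$; it divides $n$. For $\zeta\in R^*$, extend $\chi$ to $\bigoplus_j\HH_{\rm aff}T_\rho^{rj}$ by $T_\rho^r\mapsto\zeta$, and let $M(\chi,\zeta)$ be the induced $\HH$-module. We use the following known results.

\begin{theorem}
(1) {\rm([Oll2], [Vig2])} The simple supersingular $\HH$-modules are the $M(\chi,\zeta)$ with $\chi$ of level $0<\ell<n$.

(2) {\rm([Abe], [AHV])} Every simple $\HH$-module $M$ is parabolically induced from a module $M_1\otimes\dots\otimes M_s$ for a Levi subgroup $\prod GL_{m_j}(F)$. Each $M_j$ is either simple supersingular with $m_j\geq2$, or the module of invariants of a generalized Steinberg representation twisted by a character. The $M_j$ of the first kind are determined by $M$.

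(3) {\rm([OV] Theorem 1)} Taking pro-$p$ Iwahori invariants commutes with parabolic induction, which is exact, and with its right adjoint.
\end{theorem}

We call the $M_j$ of the first kind the \emph{supersingular factors} of $M$.

The supersingular $H$-modules are those with $\theta=1$. Their weights are the $(q-1)\sum_{i\in D}\omega_i$ with $\emptyset\neq D\subsetneq\Z/n$, and the level is $|D|$. Those of level $1$ have dimension $n$, and exactly one of the $T_i$ acts by $-1$ on $\chi$. We denote them by $P_n(z)$, $z\in R^*$. For $n=3$, the modules of level $1$ and $2$ are the families $P_3(z)$ and $\tilde P_3(z)$ of [Oll1].

\head{Functions of given weight:}

\vspace{2mm}

A \emph{form} is a homogeneous polynomial with coefficients in $R$. The binary forms of degree $q-1$ are exactly the functions on $\mathbf P^1(\mathbf F_q)$ with sum zero.

\begin{definition}
A function $f:G/I(1)\to R$ \emph{has weight} $\lambda$ if, for all $g\in G$ and $i\in\Z/n$, the function $h\mapsto f(g\varphi_i(h))$ is a form of degree $\lambda_i$ in the first column of $h$ modulo $\varpi$.
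\end{definition}

Left translation preserves the weight, and right translation by $\rho$ rotates it.

Fix an imaginary quadratic field $K$ in which $p$ splits, and a totally real field $B$ with $B\otimes\Qp=F$. Such a field exists by Krasner's lemma and weak approximation. Let $U_n$ be the unitary group over $B$ of the form $\sum x_j\bar x_j$ on $(BK)^n$. The choice of a prime of $K$ above $p$ identifies $U_n(F)$ with $G$.

A \emph{congruence group} is the intersection $\Gamma$ of $SU_n(B)$ with a compact open subgroup of $U_n(\mathbf A_B^{p,\infty})$. Since $U_n$ is compact at infinity, $\Gamma$ is cocompact in $SL_n(F)$. A function on $G$ is \emph{arithmetic} if it is left invariant under some congruence group.

\vspace{2mm}

\noindent\textbf{Remark 1:} Left translation by $U_n(B)$ preserves arithmetic functions, and $U_n(B)$ is dense in $G$. So a nonzero locally constant function can be translated so as not to vanish at $1$, and it stays arithmetic if it was. Its restriction to any subgroup is then nonzero.

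\begin{prop}
Let $M=M(\chi,\zeta)$ be simple supersingular, with $\chi$ of weight $\lambda$.

(1) If there is a nonzero arithmetic function of weight $\lambda$, then $M$ occurs in an irreducible admissible representation.

(2) If $q=p$ and $M$ occurs in some representation, then there is a nonzero function of weight $\lambda$.
\end{prop}

\pf (1) Let $f$ be such a function, invariant under $\Gamma$, with $f(1)\neq0$. Restrict $f$ to $SL_n(F)$. It transforms on the right by $\theta$ under $I\cap SL_n(F)$, so it extends to $G^0$ by $f(gb)=\theta(b)f(g)$ for $b\in I$.

If $P$ is the form attached to $g$ and $i$, then $T_if(g)=\sum_{a\in\mathbf F_q}P(a,1)$. This sum is $0$ if $\lambda_i<q-1$ and $-P(1,0)$ if $\lambda_i=q-1$. So $f$ is an eigenfunction of $\HH_{\rm aff}$ with character $\chi$. Extend it to $G$ by $f(g\rho^{rj})=\zeta^jf(g)$, and by zero on the other cosets of $G^0$. It is still a $\chi$-eigenfunction, and $T_\rho^rf=\zeta f$.

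Hence $M$ occurs in the space of smooth functions on $\Gamma\backslash G$ on which the central element $\rho^n$ acts by $\zeta^{n/r}$. This representation is admissible, since $\Gamma\rho^{n\Z}$ is cocompact in $G$. The subrepresentation generated by $M$ is finitely generated, so it has an irreducible quotient, and $M$ occurs in that quotient. As $F$ has characteristic $0$, quotients of admissible representations are admissible ([AHHV2] \S1).

(2) Let $v\neq0$ be a $\chi$-eigenvector in $\pi^{I(1)}$. A principal series of $SL_2(\Fp)$ has length two, so the relation $T_iv=\chi(T_i)v$ forces $v$ to generate $\mathrm{Sym}^{\lambda_i}R^2$ under $\varphi_i$. Take $f(g)=l(gv)$, where $l$ is a linear form with $l(v)\neq0$. \qed

\head{A harmonic function on the set of lattices:} ([GR], [Ku], [Liu])

\vspace{2mm}

A \emph{line} is the set of the $q+1$ lattices strictly between two lattices $L_-\subset L_+$ of $F^n$ such that $L_+/L_-\simeq\mathbf F_q^2$.

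\begin{prop}
Suppose that $F\neq\Qp$. There is a nonzero $R$-valued function on the set of lattices of $F^n$ that is invariant under a congruence group and has sum zero on every line.
\end{prop}

We recall what we need about the Weil representation of $U_n$ ([GR] \S3, [Ku], [Liu] Appendix D). Put $E=BK$, and let $\mathfrak p$ be the chosen prime of $E$ above $p$, so that $E_{\mathfrak p}=F$. Fix a nontrivial character of $\mathbf A_B/B$. Let $\mu$ be a unitary Hecke character of $E$ extending the quadratic character of $E/B$, and let $\delta\in E^*$ satisfy $\bar\delta=-\delta$. These data define a representation $\Omega=\bigotimes\Omega_w$ of $U_n(\mathbf A_B)$ on the Schwartz space of $\mathbf A_B^n$, with the following properties.

\begin{itemize}
\item[(W1)] The linear form $\Theta(\phi)=\sum_{x\in B^n}\phi(x)$ is invariant under $U_n(B)$.
\item[(W2)] At the place above $p$, $\Omega_p$ is isomorphic to $C_c^\infty(F^n,\mathbf C)$ with the action $(g\phi)(x)=\xi(\det g)\phi(g^{-1}x)$, where $\xi=\mu_{\mathfrak p}^{\pm1}|\cdot|^{-1/2}$. The sign depends on conventions and will not matter.
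\item[(W3)] At a real place where $\mu$ is $(z/|z|)^k$, there is a Gaussian function on which $U(n)$ acts by $\det^{(k+\epsilon)/2}$. Here $\epsilon=\pm1$, and $\epsilon$ changes sign with $\delta$.
\end{itemize}

\pf Fix an isomorphism $\mathbf C\simeq\overline{\mathbf Q}_p$ and normalize its valuation by $\val(q)=1$. Let $d=[F:\Qp]\geq2$.

\emph{Choice of $\mu$ and $\delta$.} In each conjugate pair of embeddings $E\to\mathbf C$, exactly one embedding induces $\mathfrak p$. So there is a CM type $\Phi$ containing exactly one embedding that induces $\mathfrak p$. Choose $\mu$ with $\mu_\tau(z)=z/|z|$ for $\tau\in\Phi$. To do so, take any unitary extension of the quadratic character and multiply it by $\nu(z/\bar z)$, where $\nu$ is a character of the compact group $U_1(B)\backslash U_1(\mathbf A_B)$ with suitable components at infinity. By (W3), we can choose the signs of $\delta$ so that the product $\phi_\infty$ of the Gaussians is fixed by $U_n(B\otimes\mathbf R)$.

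Put $\alpha=\xi(\varpi)$. We claim that
\begin{equation}\label{slope}
0<\val(\alpha)<1 .
\end{equation}
Let $x$ generate a power $\mathfrak p^m$, with $m>0$. We have $\prod_w\mu_w(x)=1$ and $\prod_{\tau\in\Phi}|\tau(x)|=q^{m/2}$. So, up to a root of unity,
$$\big(\mu_{\mathfrak p}(\varpi)^{-1}q^{1/2}\big)^m=\prod_{\tau\in\Phi}\tau(x).$$
The right side has valuation $m/d$. Hence $\val(\alpha)$ is $1/d$ or $1-1/d$, which proves (\ref{slope}).

\emph{The theta function.} For a lattice $L=gO^n$, let $\nu(L)\in\Z$ be the order of $\det g$, and view the characteristic function $1_L$ as a vector of $\Omega_p$ by (W2). For a Schwartz function $\phi'$ on $(\mathbf A_B^{p,\infty})^n$, put
$$\vartheta(L)=\alpha^{\nu(L)}\,\Theta(\phi_\infty\otimes1_L\otimes\phi').$$
We can choose $\phi'$ so that $\vartheta\neq0$. Indeed, let $\phi_p$ be the Schwartz function corresponding to $1_{O^n}$, and take $x_0\in B^n$ with $\phi_p(x_0)\neq0$. Let $\phi'$ be the characteristic function of $x_0+m(\widehat O_B^{\,p})^n$, with $m$ prime to $p$. As $m\to\infty$, $\vartheta(O^n)$ tends to $\phi_\infty(x_0)\phi_p(x_0)\neq0$.

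Let $\Gamma^*$ be the intersection of $U_n(B)$ with a compact open subgroup of $U_n(\mathbf A_B^{p,\infty})$ fixing $\phi'$. It is cocompact in $G$, so it has finitely many orbits on lattices. By (W1) and (W2), for $\gamma\in\Gamma^*$ the number $\vartheta(\gamma L)$ is $\vartheta(L)$ times a value of $\xi$ on $O^*$. This factor is a root of unity, and it is $1$ if $\det\gamma=1$. So $\val(\vartheta(L))$ takes finitely many values. We rescale $\vartheta$ so that their minimum is $0$.

On a line we have $\sum 1_L=1_{L_+}+q\,1_{L_-}$, and therefore
$$\sum\vartheta(L)=\alpha\,\vartheta(L_+)+q\alpha^{-1}\vartheta(L_-).$$
By (\ref{slope}), the right side has positive valuation. The reduction of $\vartheta$ is the required function. \qed

\head{Restriction from a ramified extension:}

\vspace{2mm}

We now use Proposition 2 over an extension of $F$ whose degree is the level. In this way it applies to $F=\Qp$ as well.

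\begin{prop}
Let $D\subset\Z/n$ have $\ell\geq1$ elements, and suppose that $(F,\ell)\neq(\Qp,1)$. Then there is a nonzero arithmetic function of weight $(q-1)\sum_{i\in D}\omega_i$.
\end{prop}

\pf Let $F'=F(\Pi)$ with $\Pi^\ell=\varpi$. Then $F'\neq\Qp$, and $F'$ has residue field $\mathbf F_q$. Choose a totally real extension $B'$ of $B$ with $B'\otimes\Qp=F'$. Let $f'$ be the function on the lattices of $F'^n$ given by Proposition 2 for $B'$.

List the preimage of $D$ in $\Z$ as an increasing sequence $(d_m)_{m\in\Z}$, so that $d_{m+\ell}=d_m+n$. Put
$$\Lambda=\sum_{m\in\Z}\Pi^mL_{d_m}=\bigoplus_{m=0}^{\ell-1}\Pi^mL_{d_m}\subset F'^n .$$
Since $L_{d_m}\subset L_{d_{m+1}}$, this is a lattice over the ring of integers of $F'$. By Remark 1 over $F'$, we may assume $f'(\Lambda)\neq0$. Put $f(g)=f'(g\Lambda)$ for $g\in G$. This function is nonzero and right $I$-invariant. It is arithmetic, because a congruence group for $B'$ meets $SU_n(B)$ in a congruence group for $B$.

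The group $\varphi_i(SL_2(O))$ moves only the $L_j$ with $j\equiv i$. If $i\notin D$, it fixes $\Lambda$, so $f(g\varphi_i(h))$ is constant in $h$.

Suppose that $i\in D$. Let $\Lambda_\pm$ be obtained from $\Lambda$ by replacing $L_j$ with $L_{j\pm1}$ for $j\equiv i$. These are again lattices for $F'$, and $\Lambda_+/\Lambda_-$ has length two. As the first column of $h$ runs over $\mathbf P^1(\mathbf F_q)$, the lattice $\varphi_i(h)\Lambda$ runs over $q+1$ distinct lattices strictly between $\Lambda_-$ and $\Lambda_+$. These form a line. So $h\mapsto f(g\varphi_i(h))$ has sum zero on $\mathbf P^1(\mathbf F_q)$, and it is a form of degree $q-1$. \qed

\head{Functions on the flags of a projective plane:}

\vspace{2mm}

From here until Theorem 2 we assume $q=p$. The first lemma is a version in characteristic $p$ of the classical bound on the degree of Killing tensors.

\begin{lemma}
Let $P(y,c)\in R[y_1,y_2,c_1,c_2]$ be homogeneous of degree $m$ in $y$ and $b$ in $c$, and of degree $<p$ in each $y_i$. Put $\partial=c_1\partial_{y_1}+c_2\partial_{y_2}$. If $\partial^aP=0$, with $a+b<p$ and $m\geq a+b$, then $P=0$.
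\end{lemma}

\pf We use induction on $b$. If $b=0$, all the partial derivatives of $P$ of order $a$ vanish, since $a<p$. As $m\geq a$ and all exponents are $<p$, this gives $P=0$.

If $b>0$, apply $\partial_{c_i}$ and then $\partial$ to the equation. We get $\partial^{a+1}\partial_{c_i}P=0$. By induction $\partial_{c_i}P=0$ for $i=1,2$, so $bP=0$. \qed

A \emph{marked flag} is a pair $(x,\eta)$ of nonzero vectors of $\Fp^3$ with $x\cdot\eta=0$. Let $N\subset SL_3(\Fp)$ be the upper unitriangular group. Marked flags are identified with $SL_3(\Fp)/N$: for a matrix $h$, the vector $x$ is the first column of $h$ and $\eta$ is the last row of $h^{-1}$. Thus $\eta$ is the cross product of the first two columns.

A function $A$ on marked flags has \emph{type} $(a,b)$ if it is a form of degree $a$ in $x\in\eta^\perp$ for each $\eta$, and a form of degree $b$ in $\eta\in x^\perp$ for each $x$. Suppose that $f$ has weight $\lambda$, that $n\geq3$, and let $SL_3(O)$ act on $(e_i,e_{i+1},e_{i+2})$. Then $h\mapsto f(gh)$ has type $(\lambda_i,\lambda_{i+1})$.

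\begin{lemma}
Let $A$ have type $(a,b)$, with $a+b\leq p-1$.

(1) If $b=0$, then $A$ is a form of degree $a$ in $x\in\Fp^3$.

(2) For $x=(u,0,w)$, the function $A(x,x\times(0,1,0))$ is a form of degree $a+b$ in $(u,w)$.

(3) For $x_0=(0,0,1)$ and $c\in\Fp^2-\{0\}$, the coefficient of $t$ in the polynomial $A\big(x_0+t(c,0),\,x_0\times(c,0)\big)$ is a form of degree $b+1$ in $c$.

The same statements hold with the roles of $x$ and $\eta$ exchanged.
\end{lemma}

\pf For $y,c\in\Fp^2$ with $c\neq0$, put $y\wedge c=y_1c_2-y_2c_1$ and
$$\eta=(y,1)\times(c,0)=(-c_2,\,c_1,\,y\wedge c),\qquad \tilde A(y,c)=A((y,1),\eta).$$
Then $\tilde A$ is a form of degree $b$ in $c$. We write its coefficients as polynomials of degree $<p$ in each $y_i$. Let $\gamma(c)=A((c,0),(0,0,1))$, which is a form of degree $a$. We claim that
\begin{equation}\label{top}
\tilde A(y,c)=\gamma(y)\,(y\wedge c)^b+(\text{terms of degree}<a+b\text{ in }y).
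\end{equation}

Let $Q=\tilde A-\gamma(y)(y\wedge c)^b$, and let $\Delta_c$ be the difference operator of the translation $y\mapsto y+c$. This translation does not change $\eta$, so $\Delta_c^a\tilde A=a!\,A((c,0),\eta)$. The latter is a polynomial in $y\wedge c$ of degree $\leq b$, whose coefficient of degree $b$ is $a!\,\gamma(c)$. Hence $\Delta_c^aQ$ has degree $<b$ in $y$, for each $c$.

Suppose that $Q$ has degree $m\geq a+b$ in $y$, and let $P$ be its part of degree $m$. Then $\partial^aP$ vanishes for every $c\in\Fp^2-\{0\}$. It is a form of degree $a+b<p$ in $c$, so it vanishes identically. Lemma 1 gives $P=0$, a contradiction. This proves (\ref{top}).

Assertion (1) follows by homogenizing (\ref{top}). For (2), take $y=(u,0)$ and $c=(0,1)$. We get a polynomial of degree $\leq a+b$ in $u$. Its coefficient of degree $a+b$ is $\gamma(1,0)$, which is the value of our function at $(u,w)=(1,0)$. By homogeneity the function is a form of degree $a+b$. For (3), formula (\ref{top}) shows that $\tilde A(tc,c)$ has degree $<p$ in $t$. So the coefficient of $t$ is the part of $\tilde A$ linear in $y$, evaluated at $y=c$. \qed

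\head{Restriction to a smaller general linear group:}

\begin{prop}
Let $n\geq3$, and let $f$ be a nonzero function of weight $\lambda$ on $GL_n(F)$. Let $\lambda'$ be obtained from the cyclic sequence $\lambda$ by one of the following operations.

(1) Replace two consecutive entries $(a,b)$, with $a+b\leq p-1$, by $a+b$.

(2) Replace three consecutive entries $(0,p-1,0)$ by $(p-1-c,\,c)$, where $0\leq c\leq p-1$.

\noindent Then there is a nonzero function of weight $\lambda'$ on $GL_{n-1}(F)$. It can be taken arithmetic if $f$ is.
\end{prop}

\pf Let $G'\simeq GL_{n-1}(F)$ be the subgroup that fixes $e_{i+1}$ and stabilizes the span of the $e_j$ with $j\not\equiv i+1$. Its pro-$p$ Iwahori subgroup is $G'\cap I(1)$. Its homomorphisms from $SL_2(O)$ are the $\varphi_m$ with $m\neq i,i+1$, together with the action $\varphi'$ on $(e_i,e_{i+2})$. Arithmetic functions on $G$ restrict to arithmetic functions on $G'$. By Remark 1, it suffices to find a nonzero function on $G$ that satisfies the conditions for $\lambda'$ with respect to these subgroups.

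(1) Let $(a,b)=(\lambda_i,\lambda_{i+1})$. The function $f$ itself works: the condition for $\varphi'$ is Lemma 2 (2).

(2) Let $(\lambda_{i-1},\lambda_i,\lambda_{i+1})=(0,p-1,0)$. For $h$ with first column $(s,t)$, write
$$f(g\varphi_i(h))=\sum_{c=0}^{p-1}f_c(g)\,s^ct^{p-1-c}.$$
Each $f_c$ is a linear combination of right translates of $f$ by $\varphi_i(SL_2(O))$. It is nonzero, because $\mathrm{Sym}^{p-1}R^2$ is irreducible under $SL_2(\Fp)$.

The group $G'\cap I(1)$ acts trivially on $L_{i+1}/L_{i-1}$, so its conjugates by $\varphi_i(SL_2(O))$ lie in $I(1)$. Hence $f_c$ is right invariant under $G'\cap I(1)$. For $m\neq i-1,i,i+1$, the image of $\varphi_m$ commutes with that of $\varphi_i$, so $f_c$ inherits the condition for $\varphi_m$.

Two conditions remain. Let $h'$ have first column $(u,w)$. Apply Lemma 2 (1) to $(e_i,e_{i+1},e_{i+2})$, and its dual version to $(e_{i-1},e_i,e_{i+1})$. We get ternary forms $P$ and $Q$ of degree $p-1$, depending on $g$, such that
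$$f\big(g\varphi'(h')\varphi_i(h)\big)=P(su,\,t,\,sw),\qquad f\big(g\varphi_{i-1}(h')\varphi_i(h)\big)=Q(tw,\,-tu,\,s).$$
The coefficients of $s^ct^{p-1-c}$ in these two expressions are forms in $(u,w)$, of degrees $c$ and $p-1-c$ respectively. \qed

\begin{prop}
Let $D\subset\Z/n$ have $\ell\geq1$ elements, with $(F,\ell)\neq(\Qp,1)$. Let
\begin{equation}\label{tent}
\lambda=\sum_{i\in D}\big(c_i\,\omega_i+(p-1-c_i)\,\omega_{i+1}\big),\qquad 0\leq c_i\leq p-1,
\end{equation}
and suppose that all the $\lambda_i$ are at most $p-1$. Then there is a nonzero arithmetic function of weight $\lambda$. Every weight of level $n-1$ has the form (\ref{tent}), with $\ell=n-1$.
\end{prop}

\pf For $i=0,\dots,n-1$, write down the block $(0,p-1,0)$ if $i\in D$ and the block $(0,0)$ otherwise. The concatenation is a weight of level $\ell$ for $GL_{2n+\ell}(F)$, and Proposition 3 applies to it. By Proposition 4 (2), we may replace the block of index $i\in D$ by $(c_i,p-1-c_i)$. By Proposition 4 (1), we may then add the last entry of each block to the first entry of the next. The result is $\lambda$, up to rotation.

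If $\lambda$ has level $n-1$, the integers $p-1-\lambda_i\geq0$ have sum $p-1$. Take $D=\{0,\dots,n-2\}$ and $c_i=p-1-\sum_{j=0}^{i}(p-1-\lambda_j)$. \qed

\head{Level one over $\Qp$:}

\vspace{2mm}

The case excluded from Propositions 3 and 5 is a real exception.

\begin{prop}
If $F=\Qp$ and $n\geq3$, every function whose weight has level $1$ is zero.
\end{prop}

\pf Suppose that $f\neq0$ has weight $\lambda$ with $\sum\lambda_i=p-1$. By Proposition 4 (1) we may assume $n=3$, and after a rotation we may assume $\lambda_0\geq1$. Put $(a,b)=(\lambda_1,\lambda_2)$, so that $a+b\leq p-2$. We take $\varpi=p$. For $k\in SL_3(\Z_p)$, let $(x,\eta)$ be the marked flag of its reduction.

\emph{Normalization.} The restrictions to $SL_3(\Z_p)$ of the left translates of $f$ span a nonzero $SL_3(\Fp)$-stable space of functions of type $(a,b)$. This space contains a nonzero $N$-invariant function. On the big cell $x_3\eta_1\neq0$, that function is a multiple of $x_3^a\eta_1^b$. A binary form of degree $<p$ is determined by its values at $p$ points of $\mathbf P^1(\Fp)$, so a function of type $(a,b)$ is determined by its restriction to the big cell. We may therefore assume that $f(k)=x_3^a\eta_1^b$.

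\emph{The derivative of $f$.} Define $W$ by
$$f(g\varphi_0(h))=f(g)\,s^{\lambda_0}+\lambda_0W(g)\,s^{\lambda_0-1}t+\cdots,$$
where $(s,t)$ is the first column of $h$. An element $u\in I(1)$ acts on $L_1/L_{-1}$ by $e_0\mapsto e_0$ and $e_1\mapsto e_1+(u_{31}/p)e_0$. Hence
\begin{equation}\label{cocycle}
W(gu)=W(g)+(u_{31}/p)\,f(g).
\end{equation}
We have $\lambda_0+\lambda_1\leq p-1$. So Lemma 2 (3), applied to $(e_0,e_1,e_2)$ with the coordinates permuted cyclically, shows that $h\mapsto W(g\varphi_1(h))$ is a form of degree $a+1$ in the first column of $h$. Its dual version, applied to $(e_2,e_3,e_4)$, shows that $h\mapsto W(g\varphi_2(h))$ is a form of degree $b+1$.

\emph{Descent to marked flags.} Let $[\,\cdot\,]$ denote the Teichm\"uller lift, taken coordinate by coordinate. Let $\tilde\eta\in\Z_p^3$ be the last row of $k^{-1}$. Put
$$\kappa(k)=\frac{\tilde\eta\cdot[x]}{p}\bmod p,\qquad C(x,\eta)=\frac{[\eta]\cdot[x]}{p}\bmod p .$$
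For $u\in I(1)$ of determinant $1$, the last row of $u^{-1}$ is $(-u_{31}+O(p^2),\,O(p),\,1+O(p))$. Also $k^{-1}[x]\equiv(1,0,0)\bmod p$. Hence $\kappa(ku)=\kappa(k)-u_{31}/p$. By (\ref{cocycle}), $W_0=W+\kappa f$ is a function on marked flags.

On $k\varphi_2(h)$, the vector $x$ is fixed and $\kappa$ is linear in the first column of $h$. So $W_0$ is a form of degree $b+1$ in $\eta$, for each $x$. On $k\varphi_1(h)$, the row $\tilde\eta$ is fixed and $\kappa-C$ is linear in $x$. So $W_0-Cf$ is a form of degree $a+1$ in $x$, for each $\eta$.

\emph{The contradiction.} Put $m=p-2-a-b$ and $Z=x_1^bx_2^m\,\eta_2^m\eta_3^a$, which has bidegree $(p-2-a,\,p-2-b)$. Then $W_0Z$ and $CfZ$ are functions on the set of unmarked flags. Summing first over $\eta$ gives $\sum W_0Z=0$, because a form of degree $p-1$ has sum zero on $\mathbf P^1(\Fp)$. Summing first over $x$ gives $\sum(W_0-Cf)Z=0$. With $v_i=x_i\eta_i$, we obtain
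$$S:=\sum_{\rm flags}v_1^b\,v_2^m\,v_3^a\;\frac{[v_1]+[v_2]+[v_3]}{p}=0\quad\text{in }\Fp .$$

We now compute $S$ directly. If $p=2$, then $a=b=m=0$, and $S$ counts the flags for which exactly two of the $v_i$ equal $1$. There are $9$ of them, so $S\neq0$.

If $p$ is odd, the flags for which some $v_i$ is zero contribute nothing. Normalize the others by $x_2=\eta_2=1$. Each triple $(v_1,v_2,v_3)=(t,1,-1-t)$ with $t\neq0,-1$ then arises $(p-1)^2\equiv1$ times. Moreover
$$\frac{[t]+1-[1+t]}{p}\equiv\sum_{j=1}^{p-1}\frac{(-t)^j}{j},$$
and this vanishes at $t=0$ and $t=-1$. So $S$ is the sum over $t\in\Fp$ of the polynomial $t^b(-1-t)^a\sum_j(-t)^j/j$. This polynomial has degree $\leq2p-3$, so $S$ is minus its coefficient of $t^{p-1}$:
$$S=(-1)^{a+b}\sum_{i=0}^a\binom ai\frac{(-1)^i}{b+i+1}=(-1)^{a+b}\frac{a!\,b!}{(a+b+1)!}.$$
This is nonzero because $a+b+1<p$, a contradiction. \qed

\noindent\textbf{Remark 2:} For $P_3(z)$ and $p=2$, Proposition 6 can be checked by hand. Suppose that $f$ is an $\mathbf F_2$-valued function on lattices, with sum zero on lines and $f(L)=1$. A point $P$ of $\mathbf P(L/2L)$ gives a lattice $L_P\supset L$ of index $2$, and a line $\Delta$ gives a lattice $L_\Delta\subset L$ of index $2$.

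On the sublattices of index $2$ of $L_P$ the function $f$ is linear. So it vanishes exactly on those that contain $x_P/2$, for some lift $x_P\in L$ of $P$. Dually, among the lattices containing $L_\Delta$ with index $2$, it vanishes exactly on those on which $\eta_\Delta/2$ is integral, for some lift $\eta_\Delta$ of an equation of $\Delta$. If $P\in\Delta$, then $f$ vanishes at one of the three lattices between $L_\Delta$ and $L_P$, so $\eta_\Delta(x_P)\equiv0\bmod4$. This realizes the Fano plane over $\Z/4$, which is impossible.

\vspace{2mm}

\noindent\textbf{Remark 3:} The preprint [OS] asserts that $\mathrm{ind}_I^G1$ is a flat, and even projective, $H$-module when $n=3$ and $q=p$. Proposition 6 is incompatible with projectivity for $F=\Qp$; it says nothing against flatness. Indeed, putting $\varepsilon=y^{-1}$ in the modules $M_3(z,y)$ of [Oll1] gives an $H$-module that is free over $R[\varepsilon]$. Its fibre at $0$ is $P_3(z)$, and its general fibre is simple and not supersingular, so it occurs by Theorem 2 below. If $\mathrm{ind}_I^G1$ were projective, its tensor product with this family would be a free $R[\varepsilon]$-module with both a zero fibre and a nonzero fibre.

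\head{The modules that occur:}

\vspace{2mm}

We return to an arbitrary finite extension $F$ of $\Qp$, and we first reduce to supersingular modules.

\begin{prop}
Let $M$ be a simple $\HH$-module. If $M$ occurs in a representation, then so does each of its supersingular factors. If each supersingular factor occurs in an admissible representation, then $M$ occurs in an irreducible admissible representation.
\end{prop}

\pf Write $M$ as the module induced from $M'=M_1\otimes\dots\otimes M_s$, as in Theorem 1 (2). Suppose that $M$ occurs in $\pi$. By adjunction and Theorem 1 (3), $M'$ occurs in the image of $\pi$ under the right adjoint of parabolic induction. Restricting that representation to $GL_{m_j}(F)$ shows that $M_j$ occurs.

Conversely, suppose that each $M_j$ occurs in an admissible representation $\pi_j$. This is automatic for the factors of Steinberg type. By Theorem 1 (3), $M$ occurs in the admissible representation induced from $\pi_1\otimes\dots\otimes\pi_s$. We pass to an irreducible subquotient as in Proposition 1. \qed

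By Propositions 1 (1) and 3, a supersingular $H$-module of level $\ell$ occurs in an irreducible admissible representation unless $(F,\ell)=(\Qp,1)$. In that case it is some $P_n(z)$. For $n=2$ it occurs, as does every simple $\HH$-module of $GL_2(\Qp)$ ([Br], [Vig1]). For $n\geq3$ it occurs in no representation, by Propositions 1 (2) and 6. Together with Proposition 7, this proves our main result.

\begin{theorem}
Let $F$ be a finite extension of $\Qp$, and let $M$ be a simple module of the Iwahori--Hecke $\overline{\mathbf F}_p$-algebra of $GL_n(F)$. The following are equivalent.
\begin{itemize}
\item[(a)] $M$ embeds in $\pi^I$ for some irreducible admissible representation $\pi$.
\item[(b)] $M$ embeds in $\pi^I$ for some smooth representation $\pi$.
\item[(c)] Either $F\neq\Qp$, or $M$ has no supersingular factor $P_m(z)$ with $m\geq3$.
\end{itemize}
\end{theorem}

When $M$ is supersingular, so is the representation in (a) ([OV] Theorem 1.1). When $q=2$ we have $I=I(1)$, so Theorem 2 covers all simple $\HH$-modules. Propositions 1, 5, 6 and 7 give the following result for $\HH$.

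\begin{theorem}
Suppose that $q=p$ and $n\geq3$.

(1) A simple supersingular $\HH$-module whose weight has the form (\ref{tent}), with $(F,\ell)\neq(\Qp,1)$, occurs in an irreducible admissible representation of $GL_n(F)$. This includes every module of level $n-1$.

(2) A simple supersingular $\HH$-module of level $1$ occurs in no smooth representation of $GL_n(\Qp)$.

(3) A simple module of the pro-$p$ Iwahori--Hecke algebra of $GL_3(\Qp)$ occurs in an irreducible admissible representation if and only if it is not supersingular of level $1$.
\end{theorem}

These theorems give embeddings $M\subset\pi^{I(1)}$, and we do not compute the whole of $\pi^{I(1)}$. For $n\geq 3$, the supersingular $\HH$-modules with $\theta\neq1$ that are not covered by Theorem 3, or by twisting those of Theorem 2, remain undecided.

\vspace{8mm}

\noindent\textbf{Bibliography:}

\begin{description}
\item[{[Abe]}] Abe, N. Modulo $p$ parabolic induction of pro-$p$-Iwahori Hecke algebra. J. reine angew. Math. 749, 2019.
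\item[{[AHHV1]}] Abe, N., Henniart, G., Herzig, F., Vign\'eras, M.-F. A classification of irreducible admissible mod $p$ representations of $p$-adic reductive groups. J. Amer. Math. Soc. 30, 2017.
\item[{[AHHV2]}] Abe, N., Henniart, G., Herzig, F., Vign\'eras, M.-F. Questions on mod $p$ representations of reductive $p$-adic groups. arXiv:1703.02063.
\item[{[AHV]}] Abe, N., Henniart, G., Vign\'eras, M.-F. On pro-$p$-Iwahori invariants of $R$-representations of reductive $p$-adic groups. Represent. Theory 22, 2018.
\item[{[Br]}] Breuil, C. Sur quelques repr\'esentations modulaires et $p$-adiques de $GL_2(\Qp)$, I. Compositio Math. 138, 2003.
\item[{[BP]}] Breuil, C., Pa\v{s}k\=unas, V. Towards a modulo $p$ Langlands correspondence for $GL_2$. Mem. Amer. Math. Soc. 216, 2012.
\item[{[GR]}] Gelbart, S., Rogawski, J. $L$-functions and Fourier--Jacobi coefficients for the unitary group $U(3)$. Invent. Math. 105, 1991.
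\item[{[HKV]}] Herzig, F., Kozio\l, K., Vign\'eras, M.-F. On the existence of admissible supersingular representations of $p$-adic reductive groups. Forum Math. Sigma 8, 2020.
\item[{[Koz]}] Kozio\l, K. Non-equivalence of pro-$p$-Iwahori invariants. arXiv:2608.19570.
\item[{[Ku]}] Kudla, S. Splitting metaplectic covers of dual reductive pairs. Israel J. Math. 87, 1994.
\item[{[Liu]}] Liu, Y. Fourier--Jacobi cycles and arithmetic relative trace formula. Cambridge J. Math. 9, 2021.
\item[{[Oll1]}] Ollivier, R. Modules simples en caract\'eristique $p$ des alg\`ebres de Hecke affines de type $A_2$. arXiv preprint, December 2002.
\item[{[Oll2]}] Ollivier, R. Compatibility between Satake and Bernstein isomorphisms in characteristic $p$. Algebra Number Theory 8, 2014.
\item[{[OS]}] Ollivier, R., S\'echerre, V. Modules universels de $GL_3$ sur un corps $p$-adique en caract\'eristique $p$. arXiv:1105.2957.
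\item[{[OV]}] Ollivier, R., Vign\'eras, M.-F. Parabolic induction in characteristic $p$. Selecta Math. 24, 2018; arXiv:1703.04921.
\item[{[Pas]}] Pa\v{s}k\=unas, V. Coefficient systems and supersingular representations of $GL_2(F)$. M\'em. Soc. Math. Fr. 99, 2004.
\item[{[Vig1]}] Vign\'eras, M.-F. Representations modulo $p$ of the $p$-adic group $GL(2,F)$. Compositio Math. 140, 2004.
\item[{[Vig2]}] Vign\'eras, M.-F. The pro-$p$-Iwahori Hecke algebra of a reductive $p$-adic group III. J. Inst. Math. Jussieu 16, 2017.
\end{description}

\end{document}
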